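\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{df}[theo]{Definition}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
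\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}{\curvearrowright}

\begin{document}

\title[Unique Cartan decomposition for actions of linear groups]{Unique Cartan decomposition for ${\rm II_1}$ factors arising from arbitrary actions of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an infinite finitely generated linear group, over any field. We prove that $\rL^\infty(X)$ is the unique Cartan subalgebra of $\rL^\infty(X)\rtimes\Gamma$, up to unitary conjugacy, for every free ergodic probability measure preserving action $\Gamma\act X$, if and only if $\Gamma$ has no infinite solvable normal subgroup. Uniqueness holds in particular for all such actions of $\SL_n(\Z)$ and of lattices in connected noncompact semisimple Lie groups with finite center. It follows that the orbit equivalence rigidity theorems of Zimmer and Furman for higher rank lattices hold at the level of ${\rm II_1}$ factors. The proof uses no approximation property of the group.
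\end{abstract}

\maketitle

\section{Introduction and main results}

A von Neumann subalgebra $A$ of a ${\rm II_1}$ factor $M$ is {\em regular} if its normalizer $\mathcal N_M(A)=\{u\in\mathcal U(M): uAu^*=A\}$ generates $M$. It is a {\em Cartan subalgebra} if it is also maximal abelian. The basic example is $\rL^\infty(X)\subset\rL^\infty(X)\rtimes\Gamma$, where $\Gamma\act(X,\mu)$ is a free ergodic probability measure preserving (pmp) action of a countably infinite group.

This inclusion carries the same information as the orbit equivalence relation of the action \cite{FM77}. When the Cartan subalgebra is unique, the relation can therefore be read off from the factor alone. Uniqueness fails in general \cite{CJ82,OP08}. Following \cite{PV11}, we call $\Gamma$ {\em $\cC$-rigid} if, for every free ergodic pmp action, all Cartan subalgebras of $\rL^\infty(X)\rtimes\Gamma$ are unitarily conjugate.

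The first uniqueness theorem is due to Ozawa and Popa \cite{OP07}, for profinite actions of free groups. Popa and Vaes then proved that nonabelian free groups and nonelementary hyperbolic groups are $\cC$-rigid, as are their direct products and lattices in rank one simple Lie groups \cite{PV11,PV12}. These proofs use weak amenability to produce almost invariant vectors for the normalizer. The results of \cite{PV11,PV12} are in turn the main input for amalgamated free products \cite{Io12} and for the type ${\rm III}$ theorems of \cite{HV13,BHR14}. See also \cite{CTY26} for certain relatively hyperbolic groups.

The groups for which orbit equivalence is best understood have remained out of reach. Actions of lattices in simple Lie groups of higher rank obey the rigidity theorems of Zimmer \cite{Zi84} and Furman \cite{Fu99a,Fu99b}, but these lattices are not weakly amenable \cite{Ha16}, and $\SL_3(\Z)$ even fails the approximation property \cite{LS11}. Whether they are $\cC$-rigid is a well-known problem (see \cite{Io18,BIP21}). The closest result is due to Boutonnet, Ioana and Peterson \cite{BIP21}: for these groups, every {\em weakly compact} Cartan subalgebra is unitarily conjugate to $\rL^\infty(X)$. The recent preprint \cite{OA26} treats the rigidity of the group factors of such lattices; it is not used here.

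In this paper we solve the problem, and we determine exactly which finitely generated linear groups are $\cC$-rigid.

\subsection*{Statement of the main results}

\begin{letterthm}\label{thmA}
Let $K$ be any field and $\Gamma<\GL_n(K)$ an infinite finitely generated group. The following conditions are equivalent.
\begin{enumerate}
\item Every solvable normal subgroup of $\Gamma$ is finite.
\item For every free ergodic pmp action $\Gamma\act(X,\mu)$, every Cartan subalgebra of $\rL^\infty(X)\rtimes\Gamma$ is unitarily conjugate to $\rL^\infty(X)$.
\end{enumerate}
\end{letterthm}

By the Tits alternative, (1) says that the amenable radical of $\Gamma$ is finite. It holds for $\SL_n(\Z)$ and $\SL_n(\Z[1/p])$ with $n\geq2$, for $\SL_n(\Z[t])$ with $n\geq3$, and for every finitely generated Zariski dense subgroup of a connected semisimple algebraic group. The implication (2) $\Rightarrow$ (1) is a variant of a construction from \cite{OP08}. The converse is a special case of our second result, which allows arbitrary tracial coefficients. The notation $\preceq$ and relative amenability are recalled in Section \ref{prelim}.

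\begin{letterthm}\label{thmB}
Let $\Gamma$ be an infinite finitely generated group with a linear representation whose kernel is finite and whose image has no infinite solvable normal subgroup. Let $\Gamma\act(B,\tau)$ be a trace preserving action on a tracial von Neumann algebra with separable predual, such that $M=B\rtimes\Gamma$ is a factor.

If $A\subset M$ is regular and amenable relative to $B$, then $A\preceq_M B$. In particular, $\Gamma$ is $\cC$-rigid.
\end{letterthm}

Theorem \ref{thmB} applies to every lattice in a connected noncompact semisimple Lie group with finite center. In higher rank, it turns the known orbit equivalence rigidity theorems into statements about factors.

\begin{lettercor}\label{corC}
Let $\Gamma$ be a lattice in a connected simple Lie group $G$ with finite center and real rank at least $2$. Let $\Gamma\act X$ be a free ergodic pmp action and put $M=\rL^\infty(X)\rtimes\Gamma$. Assume that $M$ is stably isomorphic to $\rL^\infty(Y)\rtimes\Lambda$ for a free ergodic pmp action of an arbitrary countable group $\Lambda$.
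\begin{enumerate}
\item The two actions are stably orbit equivalent, and a finite index subgroup of $\Lambda$ maps with finite kernel onto a lattice of $\Ad(G)$.
\item If $\Gamma\act X$ is the linear action $\SL_n(\Z)\act\mathbf T^n$, $n\geq3$, then the two actions are virtually conjugate.
\end{enumerate}
Moreover, if $G$ has trivial center, then $M$ has trivial fundamental group.
\end{lettercor}

In particular, for $n>m\geq3$, factors arising from free ergodic pmp actions of $\SL_n(\Z)$ and $\SL_m(\Z)$ are never stably isomorphic.

Linearity enters only through two properties of the group. One is proper proximality \cite{BIP21}. The other, which we call {\em polynomial factorization} (Definition \ref{def-pf}), concerns products $agb$ in which $g$ is a random word. It says that, once $a$ and $b$ avoid exceptional sets that are exponentially unlikely to contain any given element, the product determines them up to polynomially many choices.

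\begin{letterthm}\label{thmD}
The conclusions of Theorem \ref{thmB} hold for every finitely generated properly proximal group $\Gamma$ with polynomial factorization.
\end{letterthm}

All our results concern trace preserving actions. We do not treat nonsingular actions.

\subsection*{Comments on the proofs}

As in \cite{OP07,PV11,PV12}, we construct vectors that are almost invariant under the normalizer $\cG=\mathcal N_M(A)$. As in \cite{BIP21}, such vectors contradict proper proximality unless $A\preceq_M B$. What is new is the way they are obtained.

We approximate finitely many elements of $\cG$ by elements with finite Fourier support. This gives two averaging operators: an operator $Q$ on $\rL^2(M)$ that almost fixes $1$, and an operator $T$ on the space where the vectors are sought. We must show that $\|T\|$ is close to $1$. If the moments of $Q$ were bounded by those of $T$ up to a polynomial factor, this would follow by taking $k$-th roots, as in the argument of Cowling, Haagerup and Howe \cite{CHH88}.

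We obtain such a bound by a counting argument in the spirit of Haagerup's inequality \cite{Ha79}, but only after inserting a random word of length $j$ on each side and discarding the exceptional sets. This creates an error $e^{-cj}$. To remove the random words again, we approximate their letters by linear combinations of elements of $\cG$. This is where regularity is essential. It gives a third operator $R$ that almost fixes $1$, and we find that the mixed moments $\langle Q^kR^i1,R^{i'}1\rangle$ are exponentially small when $T$ has spectral gap. An elementary polynomial approximation shows that this is impossible. No decay of the Fourier coefficients of the normalizing unitaries is needed.

For linear groups, both hypotheses of Theorem \ref{thmD} come from one Schottky set that works simultaneously for enough absolute values of the field. The construction follows ideas of Abels, Margulis and Soifer \cite{AMS95}, and the absolute values are chosen as in the work of Guentner, Higson and Weinberger \cite{GHW05}. Our use of Schottky sets is close to that in \cite{Go22}, and the polynomial count is a form of Lafforgue's estimate on the size of intervals \cite{La00}.

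\tableofcontents

\section{Preliminaries}\label{prelim}

Throughout, $(B,\tau)$ is a tracial von Neumann algebra with separable predual, $\Gamma\act(B,\tau)$ is a trace preserving action, and $M=B\rtimes\Gamma$ has canonical unitaries $(u_a)_{a\in\Gamma}$. We view $M$ inside $\rL^2(M)$. We denote by $M_0\subset M$ the $*$-algebra of finite sums $\sum_a b_au_a$ with $b_a\in B$, and by $\Ball(\cdot)$ the unit ball for the operator norm. For $x\in M$ and $\eta\in\rL^2(M)$, put $\rho(x)\eta=\eta x^*$. The map $\rho$ is multiplicative and conjugate linear.

\subsection{Intertwining techniques}

Let $A\subset M$ be a von Neumann subalgebra. By Popa's criterion \cite[Corollary 2.3]{Po03}, we have $A\npreceq_M B$ if and only if there is a net of unitaries $w_k\in\mathcal U(A)$ such that $\|E_B(xw_ky)\|_2\to0$ for all $x,y\in M$. The reader may take this as the definition. If $M$ is a factor and $A,B$ are Cartan subalgebras, then $A\preceq_M B$ if and only if $A$ and $B$ are unitarily conjugate \cite[Theorem A.1]{Po01}.

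\subsection{Relative amenability}

By \cite[Theorem 2.1]{OP07}, $A$ is amenable relative to $B$ if and only if there is a net $\xi_k$ in the $M$-$M$-bimodule $\mathcal K=\rL^2(M)\otimes_B\rL^2(M)$ such that $\langle x\xi_k,\xi_k\rangle\to\tau(x)$ for all $x\in M$ and $\|a\xi_k-\xi_ka\|\to0$ for all $a\in A$. This holds whenever $A$ is amenable.

\begin{lem}\label{lem-Phi}
If $A$ is amenable relative to $B$, there is a unital completely positive map $\Phi:\ell^\infty(\Gamma)\to\mathbf B(\rL^2(M))$ whose range commutes with $B$ and $\rho(A)$, and such that $u_g\Phi(1_\Omega)u_g^*=\Phi(1_{g\Omega})$ for all $g\in\Gamma$ and $\Omega\subset\Gamma$.
\end{lem}

\begin{proof}
We have $\langle x\xi_ka,\xi_k\rangle\to\tau(xa)$ for $x\in M$ and $a\in A$. So the $M$-$A$-bimodule $\rL^2(M)$ is weakly contained in $\mathcal K$. By Arveson's theorem, the resulting $*$-homomorphism extends to a unital completely positive map $\Psi:\mathbf B(\mathcal K)\to\mathbf B(\rL^2(M))$, which has the left action of $M$ and the right action of $A$ in its multiplicative domain. Let $\ell^\infty(\Gamma)$ act diagonally on $\mathcal K=\bigoplus_{a}u_a\otimes_B\rL^2(M)$. This action commutes with the left action of $B$ and the right action of $M$, and $u_g1_\Omega u_g^*=1_{g\Omega}$. Take for $\Phi$ the restriction of $\Psi$.
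\end{proof}

\subsection{Standard forms}

We denote by $\rL^2(\cD)$ the standard form of a von Neumann algebra $\cD$, viewed as a $\cD$-$\cD$-bimodule, and by $\rL^2(\cD)^+$ its self-dual cone (see \cite[Chapter IX]{Ta03}). The next lemma is a case of the inequality between the harmonic and geometric means of two positive forms \cite{PW75}.

\begin{lem}\label{lem-split}
Let $\cD$ have separable predual. For all $\xi,\xi'\in\rL^2(\cD)^+$ and $x\in\cD$,
$$\inf_{y\in\cD}\left(\|(x-y)\xi\|^2+\|y^*\xi'\|^2\right)\leq\langle x\xi x^*,\xi'\rangle.$$
\end{lem}

\begin{proof}
Adding a small multiple of a faithful normal state to the functionals defined by $\xi$ and $\xi'$ increases the left side and changes the right side by a small amount. So we may assume that both functionals are faithful. Let $\Delta$ be the relative modular operator, so that $\Delta^{1/2}$ is the closure of $y\xi\mapsto\xi'y$. With $e=1_{[0,1]}(\Delta)$, we have
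$$\|x\xi-ex\xi\|^2+\|\Delta^{1/2}ex\xi\|^2\leq\|\Delta^{1/4}x\xi\|^2=\langle x\xi,\xi'x\rangle=\langle x\xi x^*,\xi'\rangle.$$
Now approximate $ex\xi$ in the graph norm of $\Delta^{1/2}$ by vectors $y\xi$, and note that $\|\xi'y\|=\|y^*\xi'\|$.
\end{proof}

\subsection{Proper proximality and polynomial factorization}

Let $\bS(\Gamma)$ be the C$^*$-algebra of all $f\in\ell^\infty(\Gamma)$ such that $\lim_{a\to\infty}(f(ak)-f(a))=0$ for every $k\in\Gamma$. We say that $\Gamma$ is {\em properly proximal} if no state on $\bS(\Gamma)$ is invariant under left translations. This agrees with the definition of \cite{BIP21} by \cite[Theorem 6.1]{DKP23}, but we only use the formulation just given. When $\Gamma$ is infinite, a left invariant state vanishes on $c_0(\Gamma)$.

\begin{df}\label{def-pf}
Let $\Gamma$ be finitely generated, with word length $|\cdot|$. We say that $\Gamma$ has {\em polynomial factorization} if there are a nonempty finite set $S=S^{-1}\subset\Gamma$, constants $c,C,d>0$ and, for every $j\geq1$ and every word $w=(s_1,\dots,s_j)\in S^j$, two sets $\Omega_w,\Omega'_w\subset\Gamma$ with the following properties. Write $g_w=s_1\cdots s_j$.
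\begin{itemize}
\item[(P1)] For all $a\in\Gamma$ and $j\geq1$, the proportion of $w\in S^j$ with $a\notin\Omega_w$ is at most $Ce^{-cj}$. The same holds for $\Omega'_w$.
\item[(P2)] For all $w\in S^j$ and $r\geq0$, every element of $\Gamma$ belongs to $ag_w\Omega'_w$ for at most $C(r+j)^d$ elements $a\in\Omega_w$ with $|a|\leq r$.
\end{itemize}
\end{df}

The set $S$ need not generate $\Gamma$, and the property does not depend on the word length.

\begin{lem}\label{lem-index}
Proper proximality and polynomial factorization both pass from a finite index subgroup $\Gamma_0$ to a finitely generated group $\Gamma$.
\end{lem}

\begin{proof}
Write $\Gamma=F\Gamma_0=\Gamma_0F'$, where $F,F'$ are sets of coset representatives. For polynomial factorization, replace $\Omega_w$ by $F\Omega_w$ and $\Omega'_w$ by $\Omega'_wF'$. For proper proximality, put $\tilde f(at)=f(a)$ for $a\in\Gamma_0$ and $t\in F'$. Then $f\mapsto\tilde f$ is a $\Gamma_0$-equivariant unital $*$-homomorphism $\bS(\Gamma_0)\to\bS(\Gamma)$.
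\end{proof}

\section{Almost invariant vectors for the normalizer}\label{sec-vectors}

In this section and the next, $\Gamma$ has polynomial factorization and we keep the notation of Definition \ref{def-pf}. We fix a regular subalgebra $A\subset M$ that is amenable relative to $B$, and we put $\cG=\mathcal N_M(A)$.

\subsection{Two representations of a semigroup}

\begin{nota}\label{nota}
Let $\cD\subset\mathbf B(\rL^2(M))$ be the von Neumann algebra generated by $B$ and $\rho(A)$. It is normalized by the $u_a$ and by the $\rho(n)$, $n\in\cG$, and these two families commute. Form the crossed product
$$\cM=\cD\rtimes\Gamma,\qquad \rL^2(\cM)=\bigoplus_{a\in\Gamma}\rL^2(\cD)u_a.$$
It contains $M=B\rtimes\Gamma$ and $\rho(A)$ as commuting subalgebras. For $n\in\cG$, the automorphism $\Ad\rho(n)$ of $\cD$ extends to an automorphism $\theta_n$ of $\cM$ that fixes $M$ pointwise. Its canonical implementation $U_n\in\mathcal U(\rL^2(\cM))$ preserves each summand $\rL^2(\cD)u_a$.

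Let $\cM_0\subset\cM$ be the $*$-algebra of finite sums $X=\sum_a x_au_a$ with $x_a\in\cD$. The same formula defines an operator on $\rL^2(M)$, so $\cM_0$ also acts on $\rL^2(M)$. We say that $X$ has {\em length at most} $r$ if $x_a=0$ for $|a|>r$. For $\Omega\subset\Gamma$, put $X_\Omega=\sum_{a\in\Omega}x_au_a$.

For a unit vector $\eta\in\rL^2(M)$, let $\eta^\sharp\in\rL^2(\cD)^+\subset\rL^2(\cM)$ be the unit vector that defines the same state on $\cD$ as $\eta$. Then
\begin{equation}\label{eq-sharp}
u_a\eta^\sharp u_a^*=(u_a\eta)^\sharp\qquad\text{and}\qquad U_n\eta^\sharp=(\rho(n)\eta)^\sharp.
\end{equation}
\end{nota}

Let $\cC\subset\cM_0$ be the convex hull of the elements $m\rho(x)$ with $m\in\Ball(M_0)$ and $x\in\Ball(A)$. The set $\cT=\cC\times\cG$ is a unital semigroup with involution for the operations
$$(X,n)(X',n')=(X\theta_n(X'),nn'),\qquad (X,n)^*=(\theta_n^{-1}(X^*),n^*).$$
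It has two $*$-representations by contractions:
$$\pi(X,n)\eta=X\rho(n)\eta\quad\text{on }\rL^2(M),\qquad \Pi(X,n)\xi=X(U_n\xi)X^*\quad\text{on }\rL^2(\cM).$$
The following theorem replaces the weak compactness results of \cite{OP07,PV11}. It is essential that $\delta$ does not depend on $\nu$, and in particular not on the lengths of the elements in its support.

\begin{theo}\label{thm-transfer}
For every $\eps\in(0,1)$ there is $\delta>0$ with the following property. If $\nu$ is a finitely supported probability measure on $\cT$ such that
$$\int\re\langle\pi(t)1,1\rangle\,{\rm d}\nu(t)\geq1-\delta,$$
then there is a unit vector $\xi\in\rL^2(\cM)$ such that
$$\int\re\langle\Pi(t)\xi,\xi\rangle\,{\rm d}\nu(t)\geq1-\eps.$$
\end{theo}

\subsection{Estimates for generic Fourier supports}

Take $\Phi$ as in Lemma \ref{lem-Phi}. Its range commutes with $\cD$. For every word $w$, put
$$\zeta_w=u_{g_w}\Phi(1_{\Omega'_w})1\in\rL^2(M).$$
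Then $\|\zeta_w\|_2\leq1$ and $\|u_{g_w}-\zeta_w\|_2^2\leq\langle\Phi(1_{\Gamma\setminus\Omega'_w})1,1\rangle$. Let $\E$ denote the average over $w\in S^j$. By (P1), we have for all $m\in\Ball(M_0)$
\begin{equation}\label{eq-errors}
\E\|u_{g_w}-\zeta_w\|_2^2\leq Ce^{-cj},\quad \E\|m-m_{\Omega_w}\|_2^2\leq Ce^{-cj},\quad \E\|m-m_{\Omega_w^{-1}}\|_2^2\leq Ce^{-cj}.
\end{equation}

\begin{lem}\label{lem-one}
Let $w\in S^j$ and $n\in\cG$. Let $X=\sum_{a\in\Omega_w}x_au_a\in\cM_0$ have length at most $r$. Then
$$\|X\rho(n)\zeta_w\|_2^2\leq C(r+j)^d\sum_a\|x_au_a\rho(n)u_{g_w}\|_2^2.$$
In particular, $\|X\zeta_w\|_2^2\leq C(r+j)^d\|X\|_2^2$ when $X\in M_0$.
\end{lem}

\begin{proof}
Since $\rho(n)$ normalizes $\cD$ and commutes with the $u_a$, we may assume that $n=1$. For $a\in\Omega_w$ with $|a|\leq r$, put $\Phi_a=\Phi(1_{ag_w\Omega'_w})$. Then $X\zeta_w=\sum_a\Phi_a(x_au_au_{g_w})$. By (P2), $\sum_a\Phi_a^2\leq\sum_a\Phi_a\leq C(r+j)^d$. This bounds the square of the norm of the row operator $(\Phi_a)_a$.
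\end{proof}

Applying this estimate from both sides allows us to compare $\pi$ with $\Pi$.

\begin{lem}\label{lem-two}
Let $w,w'$ be words of length at most $j$ and put $\Omega=\Omega_w\cap\Omega_{w'}^{-1}$. Let $n,n'\in\cG$ and put $\eta=\rho(n)u_{g_w}$, $\eta'=\rho(n')u_{g_{w'}}$. For every $X\in\cM_0$ of length at most $r$,
$$|\langle X_\Omega\,\rho(n)\zeta_w,\rho(n')\zeta_{w'}\rangle|^2\leq2C(r+j)^d\,\langle X\eta^\sharp X^*,\eta'^\sharp\rangle.$$
\end{lem}

\begin{proof}
Write $X=\sum_ax_au_a$. Let $Y=\sum_{a\in\Omega}y_au_a\in\cM_0$ be any element of length at most $r$. The left side is at most
$$2\|(X_\Omega-Y)\rho(n)\zeta_w\|_2^2+2\|Y^*\rho(n')\zeta_{w'}\|_2^2.$$
The element $X_\Omega-Y$ is supported in $\Omega_w$, and $Y^*$ is supported in $\Omega_{w'}$. By Lemma \ref{lem-one}, the last quantity is at most
$$2C(r+j)^d\sum_{a\in\Omega}\left(\|(x_a-y_a)(u_a\eta)^\sharp\|^2+\|y_a^*\eta'^\sharp\|^2\right).$$
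By Lemma \ref{lem-split}, the infimum of the $a$-th term over $y_a\in\cD$ is at most $\langle x_a(u_a\eta)^\sharp x_a^*,\eta'^\sharp\rangle$. These numbers are nonnegative for all $a\in\Gamma$. Their sum over $\Gamma$ equals $\langle X\eta^\sharp X^*,\eta'^\sharp\rangle$, by \eqref{eq-sharp} and the orthogonality of the spaces $\rL^2(\cD)u_a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-transfer}}

We first show how to recover an almost fixed vector from its images under high powers of an operator, at a small exponential cost. For $\beta\in(0,1/2)$ and $J\geq1$, put
$$F_{J,\beta}(t)=\sum_{0\leq l\leq\beta J}\binom Jl(1-t)^lt^{J-l}\qquad\text{and}\qquad h(\beta)=\beta(2-\log\beta).$$
Note that $h(\beta)\to0$ as $\beta\to0$.

\begin{lem}\label{lem-filter}
The polynomial $F_{J,\beta}$ is a linear combination of the $t^k$ with $J/2\leq k\leq J$, and the sum of the absolute values of its coefficients is at most $e^{h(\beta)J}$. If $Q$ is a positive contraction and $\eta$ is a unit vector with $\langle Q\eta,\eta\rangle\geq1-\beta/100$, then $F_{J,\beta}(Q)$ is a contraction and $\|F_{J,\beta}(Q)\eta-\eta\|\leq1/10$.
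\end{lem}

\begin{proof}
The sum of the absolute values of the coefficients is at most
$$\sum_{l\leq\beta J}\binom Jl2^l\leq\beta^{-\beta J}(1+2\beta)^J\leq e^{h(\beta)J}.$$
For $t\in[0,1]$, the number $1-F_{J,\beta}(t)$ is the probability that a binomial variable with parameters $(J,1-t)$ exceeds $\beta J$. By Markov's inequality, $(1-F_{J,\beta}(t))^2\leq1-F_{J,\beta}(t)\leq(1-t)/\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-transfer}]
We choose the constants in the following order.
\begin{itemize}
\item Take $\beta_1\in(0,1/2)$ with $h(\beta_1)\leq c/16$.
\item The linear span of $\cG$ is a weakly dense $*$-subalgebra of $M$. By Kaplansky's theorem, it contains contractions $y_s$, $s\in S$, with $y_{s^{-1}}=y_s^*$ and so close to $u_s$ in $\|\cdot\|_2$ that the positive contraction
$$R=\Big(\frac1{|S|}\sum_{s\in S}u_s\rho(y_s)\Big)^2$$
satisfies $\langle R1,1\rangle\geq1-\beta_1/100$.
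\item Take $N\geq1$ such that each $y_s$ is a linear combination of elements of $\cG$ whose coefficients have $\ell^1$-norm at most $N$.
\item Take an integer $L\geq1$ with $N^4(1-\eps/2)^{L/4}\leq e^{-c/2}$.
\item Take $\beta_2\in(0,1/2)$ with $Lh(\beta_2)\leq c/8$, and put $\delta=\beta_2/100$.
\end{itemize}

Assume that $\nu$ satisfies the hypothesis but not the conclusion. Let $\nu^*$ be the image of $\nu$ under the involution, and put $\tilde\nu=\frac12\delta_{(1,1)}+\frac14(\nu+\nu^*)$. Then $Q=\int\pi\,{\rm d}\tilde\nu$ and $T=\int\Pi\,{\rm d}\tilde\nu$ are positive contractions with
$$\langle Q1,1\rangle\geq1-\delta\qquad\text{and}\qquad\|T\|\leq1-\eps/2.$$

\begin{claim}
There is a polynomial $p$ such that, for all $J\geq1$ and all integers $i,i'\in[J/2,J]$ and $k\in[LJ/2,LJ]$,
$$|\langle Q^kR^i1,R^{i'}1\rangle|\leq p(J)e^{-cJ/2}.$$
\end{claim}

\begin{proof}[Proof of the Claim]
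Let $(X,n)$, $w$ and $w'$ be independent, where $(X,n)$ has law $\tilde\nu^{*k}$ and $w,w'$ are uniform in $S^{2i}$ and $S^{2i'}$. For $w=(s_1,\dots,s_{2i})$, put $y_w=y_{s_1}\cdots y_{s_{2i}}$, and similarly for $w'$. Write $g=g_w$, $g'=g_{w'}$ and $\Omega=\Omega_w\cap\Omega_{w'}^{-1}$. Then $\langle Q^kR^i1,R^{i'}1\rangle=\E I$, where
$$I=\langle X\rho(ny_w)u_g,\rho(y_{w'})u_{g'}\rangle.\quad\text{Put}\quad I'=\langle X_\Omega\,\rho(ny_w)\zeta_w,\rho(y_{w'})\zeta_{w'}\rangle.$$
There is a constant $r_0$, depending on $\nu$, such that $X$ is a convex combination of elements $m\rho(x)$ with $x\in\Ball(A)$ and $m\in\Ball(M_0)$ of length at most $r_0LJ$. We fix such a decomposition for each value of $X$, and put $p_J=C(r_0LJ+2J)^d$.

We first compare $I$ and $I'$. By convexity, it suffices to treat $X=m\rho(x)$. Put $m'=m_{\Omega_w}$, $m''=m_\Omega$, $z=xny_w$ and $z'=y_{w'}$. The elements $z$ and $z'$ are contractions, and
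\begin{align*}
I-I'={}&\langle(m-m')u_gz^*,u_{g'}z'^*\rangle+\langle m'(u_g-\zeta_w)z^*,u_{g'}z'^*\rangle\\
&+\langle m'\zeta_wz^*,(u_{g'}-\zeta_{w'})z'^*\rangle+\langle(m'-m'')\zeta_wz^*,\zeta_{w'}z'^*\rangle.
\end{align*}
In the second term, we move $m'$ and $z^*$ to the other side and use $\|m'^*u_{g'}z'^*z\|_2\leq\|m'\|_2\leq1$. In the third and fourth terms, we use Lemma \ref{lem-one}. We obtain
$$|I-I'|\leq\|m-m_{\Omega_w}\|_2+\|u_g-\zeta_w\|_2+p_J^{1/2}\left(\|u_{g'}-\zeta_{w'}\|_2+\|m-m_{\Omega_{w'}^{-1}}\|_2\right).$$
Both words have length at least $J$ and are independent of $m$. So \eqref{eq-errors} gives
\begin{equation}\label{eq-compare}
\E|I-I'|\leq2(1+p_J^{1/2})\,C^{1/2}e^{-cJ/2}.
\end{equation}

To estimate $I'$, fix $w$ and $w'$. Each of $y_w$ and $y_{w'}$ is a linear combination of elements of $\cG$ whose coefficients have $\ell^1$-norm at most $N^{2J}$. Let $v,v'\in\cG$, and put $\eta=\rho(v)u_g$ and $\eta'=\rho(v')u_{g'}$. By Lemma \ref{lem-two} and \eqref{eq-sharp},
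$$|\langle X_\Omega\,\rho(nv)\zeta_w,\rho(v')\zeta_{w'}\rangle|^2\leq2p_J\,\langle\Pi(X,n)\eta^\sharp,\eta'^\sharp\rangle.$$
The average of the right side over $(X,n)$ is $2p_J\langle T^k\eta^\sharp,\eta'^\sharp\rangle\leq2p_J\|T\|^k$. Hence
$$\E|I'|\leq N^{4J}(2p_J)^{1/2}(1-\eps/2)^{LJ/4}\leq(2p_J)^{1/2}e^{-cJ/2}.$$
Together with \eqref{eq-compare}, this proves the Claim.
\end{proof}

Put $a_J=\langle F_{LJ,\beta_2}(Q)F_{J,\beta_1}(R)1,F_{J,\beta_1}(R)1\rangle$. By Lemma \ref{lem-filter}, $|a_J-1|\leq3/10$ for all $J$. On the other hand, expanding the three polynomials and using the Claim, we get
$$|a_J|\leq e^{(Lh(\beta_2)+2h(\beta_1))J}\,p(J)e^{-cJ/2}\leq p(J)e^{-cJ/4}.$$
This is a contradiction for $J$ large.
\end{proof}

\section{Proof of Theorem \ref{thmD}}

We keep the setting of Section \ref{sec-vectors}. Assume that $M$ is a factor and that $A\npreceq_M B$. We will show that $\Gamma$ is not properly proximal.

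Let $\ell^\infty(\Gamma)$ act diagonally on $\rL^2(\cM)=\bigoplus_a\rL^2(\cD)u_a$, and write $P_E$ for the projection given by $E\subset\Gamma$. This action commutes with the $U_n$ and with the left and right actions of $\cD$, and $u_g^*fu_g=f(g\,\cdot)$. Fix finite sets $F\subset\Gamma$ and $\cF\subset\Ball(\bS(\Gamma))$, and fix $\eps_0>0$. It suffices to find a unit vector $\xi\in\rL^2(\cM)$ such that
\begin{equation}\label{eq-goal}
|\langle fu_g\xi,u_g\xi\rangle-\langle f\xi,\xi\rangle|\leq5\eps_0\qquad\text{for all }g\in F,\ f\in\cF.
\end{equation}
Indeed, a weak$^*$ limit of the corresponding vector states is then a left invariant state on $\bS(\Gamma)$.

Choose a nonempty finite set $\cG_0\subset\cG$ and scalars $\lambda_{g,n}$ such that
$$\sum_{g\in F}\Big\|u_g-\sum_{n\in\cG_0}\lambda_{g,n}n\Big\|_2^2<\eps_0^2.$$
Below, the constants in $O(\cdot)$ depend only on these data. Let $\eps>0$ be small, and let $\delta\leq\eps$ be given by Theorem \ref{thm-transfer}.

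\medskip
{\bf Step 1: choice of the measure.} We define four finite families of elements $t\in\cT$, all satisfying $\|\pi(t)1-1\|_2\leq\delta$.

(a) For $n\in\cG_0$, choose $m_n\in\Ball(M_0)$ with $\|m_n-n\|_2\leq\delta$. The first family consists of the pairs $(m_n,n)$. Put
$$d_g=u_g-\sum_{n\in\cG_0}\lambda_{g,n}m_n\qquad\text{and}\qquad y=\sum_{g\in F}(d_g^*d_g+d_gd_g^*)\in M_0.$$
Then $\|y\|=O(1)$, and $\tau(y)\leq2\eps_0^2$ if $\eps$ is small enough.

(b) The element of minimal norm in the $\|\cdot\|_2$-closed convex hull of $\{v^*yv:v\in\cG\}$ commutes with $\cG$, so it equals $\tau(y)1$. We can thus choose $v_1,\dots,v_H\in\cG$ and $m'_l\in\Ball(M_0)$ with $\|m'_l-v_l\|_2\leq\delta$, such that
$$\bar y=\frac1H\sum_{l=1}^Hm_l'^*ym'_l\qquad\text{satisfies}\qquad\|\bar y-\tau(y)1\|_2\leq\eps\delta/4.$$
The second family consists of the pairs $(m'_l,v_l)$.

(c) Choose a real polynomial $p$ such that, for $t\in[0,\|y\|]$, we have $0\leq p(t)\leq1$ and $tp(t)^2\leq\tau(y)+\eps$, and moreover $p(t)\geq1-\delta/2$ when $t\leq\tau(y)+\eps/2$. Then $e=p(\bar y)\in\Ball(M_0)$ is positive and $\|e\bar ye\|\leq\tau(y)+\eps$. By Chebyshev's inequality, $\|e-1\|_2\leq\delta$. The third family is $\{(e,1)\}$.

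(d) For $n\in\cG_0$, define a contraction $V_n$ on $\rL^2(\cM)$ by $V_n\xi=(U_n\xi)m_n^*$. Since $m_n\in M_0$ and $\cF\subset\bS(\Gamma)$, there is a nonempty finite set $E\subset\Gamma$ such that
\begin{equation}\label{eq-commutator}
\|[f,V_n^*](1-P_E)\|\leq\eps\qquad\text{for all }f\in\cF,\ n\in\cG_0.
\end{equation}
Fix an integer $q\geq1/\eps$ and put $\eps'=\eps/|EE^{-1}|$. Since $A\npreceq_M B$, we can choose inductively $w_1,\dots,w_q\in\mathcal U(A)$ such that $\|E_B(w_l^*w_{l'}u_a^*)\|_2$ is as small as we wish for all $l\neq l'$ and $a\in EE^{-1}$. So there are such unitaries, and elements $k_l\in\Ball(M_0)$ with $\|k_l-w_l\|_2\leq\delta/2$, for which
$$z=\sum_{l\neq l'}\ \sum_{a\in EE^{-1}}E_B(k_l^*k_{l'}u_a^*)E_B(k_l^*k_{l'}u_a^*)^*\in B$$
has trace at most $(\eps'\delta/2)^2$. Let $b\in B$ be the spectral projection of $z$ for $[0,\eps'^2]$. Then $\|1-b\|_2\leq\delta/2$. For $l\neq l'$, the Fourier coefficients of $bk_l^*k_{l'}b$ indexed by $EE^{-1}$ have operator norm at most $\eps'$, so that $\|P_E\,bk_l^*k_{l'}b\,P_E\|\leq\eps$. Therefore
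\begin{equation}\label{eq-Y}
Y=\frac1q\sum_{l=1}^qk_lb\,\rho(w_l)\in\cC\qquad\text{satisfies}\qquad\|P_EY^*YP_E\|\leq\frac1q+\eps\leq2\eps.
\end{equation}
The fourth family is $\{(Y,1)\}$.

Let $\nu$ be the average of the uniform measures on the four families, and let $\xi$ be the unit vector given by Theorem \ref{thm-transfer}. Put $D(t)=1-\re\langle\Pi(t)\xi,\xi\rangle\geq0$. The average of $D$ over each family is at most $4\eps$.

Let $t=(X,n)$ belong to one of the families, and define $V\eta=(U_n\eta)X^*$. Since $X\in M$ or $n=1$, the contraction $V$ commutes with the left actions of $X$ and of $M$, and $\Pi(t)=XV$. Both $\re\langle V\xi,X^*\xi\rangle$ and $\re\langle X\xi,V^*\xi\rangle$ equal $1-D(t)$. It follows that the four numbers
\begin{equation}\label{eq-four}
\|X^*\xi-V\xi\|,\qquad\|X\xi-V^*\xi\|,\qquad\|\xi-X^*X\xi\|,\qquad\|\xi-VV^*\xi\|
\end{equation}
are at most $(2D(t))^{1/2}$.

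\medskip
{\bf Step 2: the vectors $d_g\xi$ and $d_g^*\xi$ are small.} Let $t=(m'_l,v_l)$, with associated operator $V$. By \eqref{eq-four}, up to errors $O(D(t)^{1/2})$ we have
$$\langle ym'_l\xi,m'_l\xi\rangle\approx\langle yV^*\xi,V^*\xi\rangle=\langle y\xi,VV^*\xi\rangle\approx\langle y\xi,\xi\rangle.$$
Averaging over $l$ gives $\langle y\xi,\xi\rangle=\langle\bar y\xi,\xi\rangle+O(\eps^{1/2})$. The third family gives $\|\xi-e^2\xi\|=O(\eps^{1/2})$. Hence
$$\langle y\xi,\xi\rangle\leq\|e\bar ye\|+O(\eps^{1/2})\leq2\eps_0^2+O(\eps^{1/2}).$$
For $\eps$ small, we conclude that $\|d_g\xi\|\leq2\eps_0$ and $\|d_g^*\xi\|\leq2\eps_0$ for all $g\in F$.

\medskip
{\bf Step 3: the vector $\xi$ almost vanishes on $E$.} By \eqref{eq-Y} and \eqref{eq-four},
$$\|P_E\xi\|\leq\|P_EY^*\|+\|\xi-Y^*Y\xi\|=O(\eps^{1/2}).$$
With \eqref{eq-commutator}, this gives $\|[f,V_n^*]\xi\|=O(\eps^{1/2})$ for all $f\in\cF$ and $n\in\cG_0$.

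\medskip
{\bf Step 4: conclusion.} For $g\in F$, the operator $Z_g=\sum_n\lambda_{g,n}V_n^*$ commutes with the left action of $M$. By Step 2 and \eqref{eq-four} for the first family, both $\|u_g\xi-Z_g\xi\|$ and $\|u_g^*\xi-Z_g^*\xi\|$ are at most $2\eps_0+O(\eps^{1/2})$. By Step 3, $\|[f,Z_g]\xi\|=O(\eps^{1/2})$ for $f\in\cF$. Thus
$$\langle fu_g\xi,u_g\xi\rangle\approx\langle fZ_g\xi,u_g\xi\rangle\approx\langle Z_gf\xi,u_g\xi\rangle=\langle f\xi,u_gZ_g^*\xi\rangle\approx\langle f\xi,\xi\rangle,$$
with a total error of at most $4\eps_0+O(\eps^{1/2})$. This proves \eqref{eq-goal} for $\eps$ small.

We have shown that $A\preceq_M B$ when $\Gamma$ is properly proximal. If $B=\rL^\infty(X)$ for a free ergodic pmp action and $A$ is a Cartan subalgebra, then $A$ is amenable, so it is unitarily conjugate to $B$ by \cite[Theorem A.1]{Po01}. \qed

\section{Schottky sets in linear groups}\label{sec-linear}

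In this section, $\G$ is a nontrivial connected semisimple algebraic group, split over the prime field of a finitely generated field $K$. We fix a finitely generated group $\Gamma$ and a homomorphism $\Gamma\to\G(K)$ with finite kernel and Zariski dense image. In particular, $\Gamma$ is infinite.

\begin{theo}\label{thm-linear}
The group $\Gamma$ has polynomial factorization and is properly proximal.
\end{theo}

\subsection{Cartan projections}

By a {\em place} $v$ of $K$ we mean a nontrivial discrete absolute value or an embedding into $\C$. We denote by $K_v$ the completion in the first case and $\C$ in the second. The field $K_v$ need not be locally compact.

Fix a split maximal torus $\mathbf T$ and the unipotent radicals $\mathbf N^\pm$ of two opposite Borel subgroups containing it. Let $\mathfrak a$ be the real span of the cocharacters of $\mathbf T$, with a Euclidean norm and with closed Weyl chamber $\mathfrak a^+$. For $t\in\mathbf T(K_v)$, define $\log t\in\mathfrak a$ by $\chi(\log t)=\log|\chi(t)|$. There is a bounded subgroup $U<\G(K_v)$ for which the Cartan and Iwasawa decompositions hold (see \cite[Section 4.4]{BT72} for discrete places):
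$$\G(K_v)=U\,\mathbf T(K_v)\,U=\mathbf T(K_v)\,\mathbf N^-(K_v)\,U.$$
Every $g$ can be written $g=ut_gu'$ with $u,u'\in U$ and $\log t_g\in\mathfrak a^+$. The vector $\kappa_v(g)=\log t_g$ depends only on $g$. A subset of $\G(K_v)$ is bounded if and only if $\kappa_v$ is bounded on it.

For every simple root $\alpha$, fix an irreducible representation $V_\alpha$ of $\G$ whose highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$. Let $\chi'_\alpha$ be its lowest weight. We give $V_{v,\alpha}=V_\alpha\otimes K_v$ the supremum norm in a fixed basis of weight vectors, and we use the associated dual and operator norms. The Cartan decomposition gives, in $V_{v,\alpha}$,
\begin{equation}\label{eq-norm}
\log\|g\|=\chi_\alpha(\kappa_v(g))+O(1),\qquad\log\|g^{-1}\|=-\chi'_\alpha(\kappa_v(g))+O(1).
\end{equation}
Here and below, implied constants may depend on the place. The $\chi_\alpha$ form a basis of $\mathfrak a^*$. So \eqref{eq-norm} shows that multiplying $g$ on either side by a fixed element changes $\kappa_v(g)$ by a bounded amount.

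The highest weight has multiplicity one, and every other weight is $\chi_\alpha-\alpha$ minus a sum of simple roots. Hence, in $V_{v,\alpha}$,
\begin{equation}\label{eq-rankone}
g=\lambda\left(e\otimes\psi+O(e^{-\alpha(\kappa_v(g))})\right)
\end{equation}
for a scalar $\lambda$, a vector $e$ and a covector $\psi$, where $\|e\|$ and $\|\psi\|$ are bounded above and below.

\begin{lem}\label{lem-interval}
For every place $v$ and every $C_0$ there is $C_1$ with the following property. Let $x,y,x',y'\in\G(K_v)$ satisfy $xy=x'y'=h$ and
$$\|\kappa_v(h)-\kappa_v(x)-\kappa_v(y)\|\leq C_0,\qquad\|\kappa_v(h)-\kappa_v(x')-\kappa_v(y')\|\leq C_0.$$
If $\|\kappa_v(x)-\kappa_v(x')\|\leq1$, then $\|\kappa_v(x^{-1}x')\|\leq C_1$.
\end{lem}

\begin{proof}
Multiplying $x,x'$ on the left and $y,y'$ on the right by elements of $U$, we may assume that $h=t_h$. It suffices to show that $z=t_x^{-1}x$ stays in a bounded set, since the same then holds for $t_{x'}^{-1}x'$, and $t_x^{-1}t_{x'}$ is bounded.

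Let $\phi_\alpha$ and $\psi_\alpha$ be the coordinate covectors of the highest and lowest weight in $V_{v,\alpha}$. We have $\|\phi_\alpha h\|/\|y\|\leq\|\phi_\alpha x\|\leq\|x\|$ and $\|\psi_\alpha x\|\leq\|\psi_\alpha h\|\,\|y^{-1}\|$. By \eqref{eq-norm} and the hypothesis, $\|\phi_\alpha z\|$ is bounded above and below, and $\|\psi_\alpha z\|$ is bounded above.

Write $z=tnu$ with $t\in\mathbf T(K_v)$, $n\in\mathbf N^-(K_v)$ and $u\in U$. Since $\phi_\alpha n=\phi_\alpha$, each $|\chi_\alpha(t)|$ is bounded above and below. So $t$ is bounded, and therefore each $\psi_\alpha n$ is bounded.

A regular cocharacter of $\mathbf T$ gives a positive grading of the polynomial ring $K_v[\mathbf N^-]$. Consider the functions $n\mapsto\psi_\alpha(ne)$, where $\alpha$ is any simple root and $e\in V_\alpha$ is a basis vector whose weight is not the lowest. They are homogeneous of positive degree. Over an algebraic closure, their only common zero is $n=1$, because the common stabilizer of the lines spanned by the $\psi_\alpha$ is the Borel subgroup $\mathbf T\mathbf N^+$. By the graded Nakayama lemma, $K_v[\mathbf N^-]$ is integral over the algebra they generate. Hence $n$ is bounded.
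\end{proof}

\subsection{Choice of places}

Write $K$ as a finite separable extension of the fraction field $K_0$ of $D=\Z[t_1,\dots,t_m]$ or $D=\mathbf F_p[t_1,\dots,t_m]$. In characteristic zero, call $z\in\C^m$ {\em generic} if its coordinates are algebraically independent. Evaluation at such a point embeds $K_0$ into $\C$. We denote by $\Sigma(z)$ the set of the $[K:K_0]$ extensions of this embedding to $K$. The next lemma is a variant of the discrete embeddability theorem of \cite{GHW05}.

\begin{lem}\label{lem-places}
There is a finite set $\Sigma_0$ of discrete places with the following property. Put $\Sigma=\Sigma_0$ in positive characteristic. In characteristic zero, put $\Sigma=\Sigma_0\cup\bigcup_{z\in Z}\Sigma(z)$, where $Z\subset\C^m$ is any Zariski dense set of generic points.

Then for every $C_0$ there is a finite set $\Sigma'$ with $\Sigma_0\subset\Sigma'\subset\Sigma$ such that, for every $C_1$, only finitely many $g\in\Gamma$ satisfy $\|\kappa_v(g)\|\leq C_0$ for all $v\in\Sigma_0$ and $\|\kappa_v(g)\|\leq C_1$ for all $v\in\Sigma'$.
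\end{lem}

\begin{proof}
Fix a faithful matrix representation of $\G$ and a basis $(e_i)$ of $K$ over $K_0$. Since $\Gamma$ is finitely generated, there is a nonzero $P\in D$ such that the matrix entries of all elements of $\Gamma$ lie in $\sum_iD[1/P]e_i$. Consider the absolute values of $K_0$ given by the prime factors of $P$ in $D$ and, if $m\geq1$, by the total degree. Let $\Sigma_0$ be the set of their extensions to $K$.

The coordinates of $x\in K$ are the traces $\operatorname{Tr}_{K/K_0}(xe_i^\vee)$, where $(e_i^\vee)$ is the dual basis. So a bound on $x$ at all extensions of a place of $K_0$ gives a bound on its coordinates at that place. If $\|\kappa_v(g)\|\leq C_0$ for all $v\in\Sigma_0$, the coordinates of the entries of $g$ are therefore of the form $f/P^N$ with $f\in D$ of degree at most $N'$, where $N$ and $N'$ depend only on $C_0$.

In positive characteristic there are finitely many such $f$. In characteristic zero, choose finitely many points of $Z$ on which no nonzero complex polynomial of degree at most $N'$ vanishes identically, and add the corresponding places to $\Sigma_0$. Only finitely many integer polynomials of degree at most $N'$ obey a given bound at these points.
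\end{proof}

\subsection{Construction of a Schottky set}

An endomorphism is {\em proximal} if it has a unique eigenvalue of maximal absolute value, counted with multiplicity. For a place $v$, let $\Theta_v$ be the set of simple roots $\alpha$ such that some element of $\Gamma$ is proximal in $V_{v,\alpha}$.

\begin{df}\label{def-schottky}
Let $S=S^{-1}\subset\Gamma$ be a finite set with at least four elements and without elements of order at most two. We say that $S$ is {\em Schottky in} $V=V_{v,\alpha}$ if there are $\epsilon\in(0,1]$ and, for every $s\in S$, a unit vector $e_s$, a unit covector $\phi_s$ and a nonzero scalar $\lambda_s$, such that:
\begin{itemize}
\item[(S1)] $\|\lambda_s^{-1}s-e_s\otimes\phi_s\|<\epsilon^2/8$.
\item[(S2)] $\phi_s(e_{s^{-1}})=0$, and $|\phi_s(e_t)|\geq\epsilon$ for all $t\neq s^{-1}$.
\item[(S3)] For every $a\in\End(V)$, each of the two inequalities $\|ae_s\|\geq\epsilon\|a\|$ and $\|\phi_sa\|\geq\epsilon\|a\|$ fails for at most $|S|/4$ elements $s\in S$.
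\end{itemize}
\end{df}

\begin{lem}\label{lem-schottky}
\begin{enumerate}
\item If $\alpha\notin\Theta_v$, then $\alpha\circ\kappa_v$ is bounded on $\Gamma$.
\item For every nonempty finite family of pairs $(v,\alpha)$ with $\alpha\in\Theta_v$, there is a set $S$ that is Schottky in all the spaces $V_{v,\alpha}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cV$ be a finite family of spaces of the form $V_{v,\alpha}$ or $V_{v,\alpha}^*$, and put $N=\max_{V\in\cV}\dim\End(V)$. By Zariski density and Burnside's theorem, $\Gamma$ spans each $\End(V)$. Since $\G$ is connected, we can choose inductively a finite set $F\subset\Gamma$ with $|F|>N|\cV|$ such that any $N$ elements of $F$ span $\End(V)$, for every $V\in\cV$. By the equivalence of norms in finite dimension, there is $\epsilon_1>0$ such that, for all $V\in\cV$ and $a,b\in\End(V)$, each of the inequalities
\begin{equation}\label{eq-generic}
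\|afb\|\geq\epsilon_1\|a\|\,\|b\|\qquad\text{and}\qquad|\tr(fa)|\geq\epsilon_1\|a\|
\end{equation}
fails for fewer than $N$ elements $f\in F$. So for given $a,b\in\Gamma$, either inequality can be achieved in all $V\in\cV$ by a single $f$.

Put $\omega_V(g)=\|\wedge^2g\|/\|g\|^2$. Suppose that $f\in F$ and $|\tr(fg)|\geq\epsilon_1\|g\|$ in $V$. The largest eigenvalue of $fg$ then has absolute value at least $\epsilon_1\|g\|/\dim V$, while the product of the two largest is $O(\omega_V(g)\|g\|^2)$. So $fg$ is proximal in $V$ as soon as $\omega_V(g)$ is small enough. By \eqref{eq-rankone}, $\omega_V(g)=O(e^{-\alpha(\kappa_v(g))})$ for $V=V_{v,\alpha}$. This proves (1).

For (2), let $\cV=\{V_1,\dots,V_l\}$ consist of the given spaces and their duals. An element is proximal in $V^*$ exactly when its inverse is proximal in $V$. Taking powers of proximal elements, we find $g_i\in\Gamma$ with $\omega_{V_i}(g_i)$ as small as we wish. Using the first inequality in \eqref{eq-generic} successively, choose $f_i\in F$ such that $g=g_1f_1g_2\cdots f_{l-1}g_l$ satisfies $\|g\|\geq\epsilon_1^{l-1}\prod_i\|g_i\|$ in every $V\in\cV$. Then $\omega_{V_i}(g)=O(\omega_{V_i}(g_i))$ for all $i$, with a constant independent of the $g_i$. By the previous paragraph, some $h=fg$ is proximal in every $V\in\cV$.

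In each of the given spaces $V$, suitable scalar multiples of $h^{k}$ and $h^{-k}$ converge as $k\to\infty$ to rank one operators $e_+\otimes\phi_+$ and $e_-\otimes\phi_-$. Here $\phi_\pm(e_\pm)\neq0$, and $\phi_\pm(e_\mp)=0$ because $\dim V\geq2$. Fix $q\geq4\max\dim V$. We claim that there are $\gamma_1,\dots,\gamma_q\in\Gamma$ such that, in each of the given spaces:
\begin{itemize}
\item $\phi_\sigma(\gamma_i^{-1}\gamma_je_{\sigma'})\neq0$ for all $i\neq j$ and all signs $\sigma,\sigma'$;
\item for each sign $\sigma$, any $\dim V$ of the vectors $\gamma_ie_\sigma$ form a basis of $V$, and any $\dim V$ of the covectors $\phi_\sigma\gamma_i^{-1}$ form a basis of $V^*$.
\end{itemize}
Indeed, by irreducibility each of these finitely many conditions is the nonvanishing of a nonzero regular function on $\G^q$ with coefficients in some $K_v$. Expanding the coefficients in a basis of $K_v$ over $K$, we see that the $K$-points where it fails lie in a proper closed subset defined over $K$. The claim follows, since $\G^q$ is irreducible and $\Gamma^q$ is dense.

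Put $S=\{\gamma_ih^{\pm k}\gamma_i^{-1}:1\leq i\leq q\}$. Take for $e_s$ and $\phi_s$ the normalizations of $\gamma_ie_\pm$ and $\phi_\pm\gamma_i^{-1}$. Then (S2) and (S3) hold for some $\epsilon$ independent of $k$; in (S3), there are fewer than $2\dim V$ failures. Condition (S2) shows that the $2q$ attracting lines are distinct, so $|S|=2q$. Finally, (S1) holds for $k$ large.
\end{proof}

\begin{prop}\label{prop-common}
There are a countable set of places $\Sigma$ as in Lemma \ref{lem-places} and a single set $S$ that is Schottky in $V_{v,\alpha}$ for all $v\in\Sigma$ and $\alpha\in\Theta_v$.
\end{prop}

\begin{proof}
In positive characteristic, apply Lemma \ref{lem-schottky} to all pairs $(v,\alpha)$ with $v\in\Sigma_0$ and $\alpha\in\Theta_v$. In characteristic zero, choose a generic point $z_0$ that maximizes $\sum_{v\in\Sigma(z_0)}|\Theta_v|$, and apply it to all such pairs with $v\in\Sigma_0\cup\Sigma(z_0)$. In both cases the family is nonempty. Otherwise all the sets $\Theta_v$ occurring in Lemma \ref{lem-places} would be empty, and $\Gamma$ would be finite by that lemma and Lemma \ref{lem-schottky}(1).

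It remains to choose $Z$ in characteristic zero. The minimal polynomial of a primitive element of $K$ over $K_0$ has simple roots at $z_0$. So for generic $z$ near $z_0$, there is a bijection $v\mapsto v_z$ from $\Sigma(z_0)$ to $\Sigma(z)$ such that $v_z(x)\to v(x)$ as $z\to z_0$, for every $x\in K$. Proximality is an open condition, so $\Theta_{v_z}\supset\Theta_v$ for $z$ near $z_0$, and equality holds by maximality. Condition (S1) is open as well, while (S2) and (S3) do not involve the matrices of the elements of $S$. Hence $S$ is Schottky in $V_{v_z,\alpha}$ for all $\alpha\in\Theta_{v_z}$ when $z$ is near $z_0$. Take for $Z$ a countable dense set of generic points in a small neighborhood of $z_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-linear}}

Fix $\Sigma$ and $S$ as in Proposition \ref{prop-common}, and let $\cV$ be the countable family of the spaces $V_{v,\alpha}$ with $v\in\Sigma$ and $\alpha\in\Theta_v$. Let $V\in\cV$, $a,b\in\Gamma$ and $s\in S$. We say that $(a,s)$ is {\em left aligned} in $V$ if $\|ae_s\|\geq\frac\epsilon2\|a\|$, and that $(s,b)$ is {\em right aligned} in $V$ if $\|\phi_sb\|\geq\frac\epsilon2\|b\|$.

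If $(a,s)$ is left aligned, (S1) shows that $\lambda_s^{-1}as$ is within $\frac\epsilon4\|ae_s\|$ of $ae_s\otimes\phi_s$. If $(s,b)$ is right aligned, then $\lambda_s^{-1}sb$ is within $\frac\epsilon4\|\phi_sb\|$ of $e_s\otimes\phi_sb$. With (S1) and (S2), this gives the following facts.
\begin{itemize}
\item[(A1)] Let $t\neq s^{-1}$. If $(a,s)$ is left aligned, so is $(as,t)$. If $(s,b)$ is right aligned, so is $(t,sb)$.
\item[(A2)] If $(s,b)$ is right aligned, then $\|\phi_{s^{-1}}sb\|\leq\frac\epsilon3\|sb\|$.
\item[(A3)] If $(a,s)$ is left aligned and $(s,b)$ is right aligned, then
$$\|asb\|\geq|\lambda_s|\tfrac{\epsilon^2}8\|a\|\,\|b\|\geq\tfrac{\epsilon^2}{16}\|as\|\,\|b\|.$$
\end{itemize}

\begin{proof}[Proof of polynomial factorization]
Call a pair $(x,y)\in\Gamma^2$ {\em straight at} $v\in\Sigma$ if $\|xy\|\geq\frac{\epsilon^2}{16}\|x\|\,\|y\|$ in $V_{v,\alpha}$ for all $\alpha\in\Theta_v$. For such pairs, consider the vector $\kappa_v(xy)-\kappa_v(x)-\kappa_v(y)$. By \eqref{eq-norm}, $\chi_\alpha$ is bounded on it for $\alpha\in\Theta_v$. By Lemma \ref{lem-schottky}(1), $\alpha$ is bounded on it for $\alpha\notin\Theta_v$. These linear forms are a basis of $\mathfrak a^*$, so the vector is bounded. Lemma \ref{lem-interval} therefore gives a constant $C_v$ such that
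\begin{equation}\label{eq-close}
\|\kappa_v(x^{-1}x')\|\leq C_v
\end{equation}
whenever $(x,y)$ and $(x',y')$ are straight at $v$, $xy=x'y'$ and $\|\kappa_v(x)-\kappa_v(x')\|\leq1$. Let $\Sigma'$ be the finite set given by Lemma \ref{lem-places} for $C_0=\max_{v\in\Sigma_0}C_v$. Let $\cV'\subset\cV$ be the finite family of spaces at the places of $\Sigma'$.

Let $w\in S^j$, and let $s_1\cdots s_l$ be the reduced word obtained from $w$ by cancelling adjacent inverse letters. If $l=0$, put $\Omega_w=\Omega'_w=\emptyset$. Otherwise, put $k=\lceil l/2\rceil$ and
\begin{align*}
\Omega_w&=\{a\in\Gamma:(as_1\cdots s_{k-1},s_k)\text{ is left aligned in every }V\in\cV'\},\\
\Omega'_w&=\{b\in\Gamma:(s_k,s_{k+1}\cdots s_lb)\text{ is right aligned in every }V\in\cV'\}.
\end{align*}

We check (P1). Let $w$ be uniform in $S^j$. Conditionally on $l$, the reduced word is uniform among the reduced words of length $l$. Fix $a\in\Gamma$ and $V\in\cV'$. Given $s_1,\dots,s_{i-1}$, the pair $(as_1\cdots s_{i-1},s_i)$ fails to be left aligned with probability at most $\frac{|S|/4}{|S|-1}\leq\frac12$, by (S3). By (A1), a failure at step $k$ forces a failure at every earlier step. So, conditionally on $l$, we have $a\notin\Omega_w$ with probability at most $|\cV'|2^{-l/2}$. Reading the word from the right gives the same bound for $\Omega'_w$. Each letter of $w$ increases the reduced length with conditional probability at least $3/4$, so
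$$\E\,2^{-l/2}\leq\left(\tfrac342^{-1/2}+\tfrac142^{1/2}\right)^j\leq(9/10)^j.$$
This proves (P1).

We check (P2). Fix $h\in\Gamma$, and suppose that $ag_wb=h$ with $a\in\Omega_w$, $b\in\Omega'_w$ and $|a|\leq r$. Put $x=as_1\cdots s_k$ and $y=s_{k+1}\cdots s_lb$. By (A3), $(x,y)$ is straight at every $v\in\Sigma'$. The point $(\kappa_v(x))_{v\in\Sigma'}$ lies in a ball of radius $O(r+j)$, which can be covered by $O((r+j)^d)$ sets of diameter $1$, where $d=|\Sigma'|\dim\mathfrak a$. If two solutions $x,x'$ give points in the same set, then \eqref{eq-close} holds for all $v\in\Sigma'$. By the choice of $\Sigma'$, the element $x^{-1}x'$ then lies in a fixed finite subset of $\Gamma$. So there are $O((r+j)^d)$ possibilities for $x$, and hence for $a$.
\end{proof}

\begin{proof}[Proof of proper proximality]
For $V=V_{v,\alpha}\in\cV$, $s\in S$ and $g\in\Gamma$, put
$$\ell_V(g)=1+\alpha(\kappa_v(g))\qquad\text{and}\qquad f_{V,s}(g)=\varphi_V\left(\|\phi_sg\|/\|g\|\right),$$
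where $\varphi_V$ equals $1$ on $[0,\epsilon/2]$, equals $0$ on $[\epsilon,\infty)$ and is affine in between. By (S3) and (A2),
\begin{equation}\label{eq-paradox}
\sum_{s\in S}f_{V,s}(g)\leq|S|/4\qquad\text{and}\qquad f_{V,s}(g)+f_{V,s^{-1}}(sg)\geq1.
\end{equation}

Let $F\supset S$ be a finite symmetric generating set of $\Gamma$. In the notation of \eqref{eq-rankone}, for $k\in F\cup\{1\}$ we have
$$\|\phi_sgk\|/\|gk\|=|\phi_s(e)|/\|e\|+O(e^{-\ell_V(g)}).$$
Hence there is $C_V\geq1$ such that, for all $g\in\Gamma$, $k\in F$ and $s\in S$, the three numbers
$$|\ell_V(gk)-\ell_V(g)|,\qquad|\ell_V(kg)-\ell_V(g)|,\qquad\ell_V(g)\,|f_{V,s}(gk)-f_{V,s}(g)|$$
are at most $C_V$. Choose weights $c_V>0$ with $\sum_Vc_VC_V<\infty$, and put
$$\ell=\sum_{V\in\cV}c_V\ell_V\qquad\text{and}\qquad f_s=\frac1\ell\sum_{V\in\cV}c_V\ell_Vf_{V,s}.$$
On a set where $\ell$ is bounded, every $\kappa_v$, $v\in\Sigma$, is bounded, by Lemma \ref{lem-schottky}(1). Such a set is finite by Lemma \ref{lem-places}. So $\ell(g)\to\infty$ as $g\to\infty$.

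Both $\ell$ and $\ell f_s$ change by a bounded amount under right multiplication by $k\in F$. It follows that $f_s\in\bS(\Gamma)$. Since $\sum_Vc_V|\ell_V(sg)-\ell_V(g)|$ is bounded, \eqref{eq-paradox} gives
$$\sum_{s\in S}f_s\leq|S|/4\qquad\text{and}\qquad\liminf_{g\to\infty}\left(f_s(g)+f_{s^{-1}}(sg)\right)\geq1.$$
A left invariant state $\mathfrak m$ on $\bS(\Gamma)$ would thus satisfy $|S|\leq2\sum_s\mathfrak m(f_s)\leq|S|/2$, which is absurd.
\end{proof}

\section{Proofs of Theorems \ref{thmA} and \ref{thmB} and of Corollary \ref{corC}}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\mathbf H$ be the Zariski closure of the image of $\Gamma$, over an algebraically closed field. Let $\mathbf H^0$ be its identity component, and let $\G$ be the quotient of $\mathbf H^0$ by its solvable radical. The preimage $\Gamma_0<\Gamma$ of $\mathbf H^0$ has finite index and has Zariski dense image in $\G$. The image of $\Gamma$ meets the radical in a solvable normal subgroup, which is finite by hypothesis. So $\Gamma_0\to\G$ has finite kernel, and $\G$ is nontrivial.

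The connected semisimple group $\G$ has a split form over the prime field. Since $\Gamma_0$ is finitely generated, its image lies in $\G(K)$ for a finitely generated field $K$. By Theorem \ref{thm-linear} and Lemma \ref{lem-index}, $\Gamma$ is properly proximal and has polynomial factorization. Theorem \ref{thmD} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
A lattice in a connected noncompact semisimple Lie group with finite center is infinite and finitely generated. Its image in the quotient of the adjoint group by the compact factors is a lattice, and the kernel is finite. By the Borel density theorem, this image has no infinite solvable normal subgroup. So Theorem \ref{thmB} applies to all these lattices.

Uniqueness of the Cartan subalgebra passes to the amplifications of $M$. By \cite{FM77}, a stable isomorphism therefore yields a stable orbit equivalence, and the fundamental group of $M$ equals that of the orbit equivalence relation. The remaining assertions are known for stable orbit equivalence: the description of $\Lambda$ in (1) is proved in \cite{Fu99a}, assertion (2) in \cite{Fu99b}, and the triviality of the fundamental group of the relation in \cite{GG88}.
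\end{proof}

The implication (1) $\Rightarrow$ (2) of Theorem \ref{thmA} is contained in Theorem \ref{thmB}. The converse is the following proposition, whose proof adapts the examples of \cite{OP08}.

\begin{prop}
Let $\Gamma$ be a finitely generated linear group with an infinite solvable normal subgroup. Then $\Gamma$ has a free ergodic pmp action whose crossed product has two Cartan subalgebras that are not unitarily conjugate.
\end{prop}

\begin{proof}
Passing to a finite index subgroup of the given solvable subgroup, we may assume that it is normal in $\Gamma$ and that its Zariski closure is connected. Each term of its derived series then has connected Zariski closure. So the last nontrivial term $\Lambda$ is an infinite abelian normal subgroup of $\Gamma$.

By Malcev's theorem, $\Gamma$ is residually finite. So it acts freely and ergodically by left translations on its profinite completion $X$, endowed with the Haar measure. Let $L$ be the closure of $\Lambda$ in $X$. It is an abelian normal subgroup, and we may replace $\Lambda$ by $\Gamma\cap L$. Let $A\subset M=\rL^\infty(X)\rtimes\Gamma$ be the abelian von Neumann algebra generated by $\rL^\infty(L\backslash X)$ and the unitaries $u_s$, $s\in\Lambda$.

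Let $x=\sum_gx_gu_g$ commute with $A$. Every $g\notin\Lambda$ acts without fixed points on $L\backslash X$, so $x_g=0$ for $g\notin\Lambda$. Commutation with the $u_s$ then forces each $x_g$ to be $L$-invariant. Hence $x\in A$, and $A$ is maximal abelian.

The unitaries $u_g$ normalize $A$. Using a Borel section, identify $X$ with $L\times(L\backslash X)$ as an $L$-space. Every character of $L$ then defines a unitary $\chi\in\rL^\infty(X)$ with $\chi u_s\chi^*\in\C u_s$ for all $s\in\Lambda$. These unitaries normalize $A$ and, together with $\rL^\infty(L\backslash X)$, they generate $\rL^\infty(X)$. So $A$ is a Cartan subalgebra.

Finally, $\|E_{\rL^\infty(X)}(xu_sy)\|_2\to0$ as $s\to\infty$ in $\Lambda$, for all $x,y\in M$. Thus $A\npreceq_M\rL^\infty(X)$, and $A$ is not unitarily conjugate to $\rL^\infty(X)$.
\end{proof}

\begin{thebibliography}{GHW05}

\bibitem[AMS95]{AMS95} H. Abels, G. A. Margulis, G. A. Soifer, {\it Semigroups containing proximal linear maps.} Israel J. Math. {\bf 91} (1995), 1--30.

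\bibitem[BHR14]{BHR14} R. Boutonnet, C. Houdayer, S. Raum, {\it Amalgamated free product type ${\rm III}$ factors with at most one Cartan subalgebra.} Compos. Math. {\bf 150} (2014), 143--174.

\bibitem[BIP21]{BIP21} R. Boutonnet, A. Ioana, J. Peterson, {\it Properly proximal groups and their von Neumann algebras.} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54} (2021), 445--482.

\bibitem[BT72]{BT72} F. Bruhat, J. Tits, {\it Groupes r\'eductifs sur un corps local, I.} Publ. Math. IH\'ES {\bf 41} (1972), 5--251.

\bibitem[CTY26]{CTY26} I. Chifan, K. Toyosawa, Z. Yang, {\it Relative biexactness for relative hyperbolic groups and some applications.} arXiv:2608.23991.

\bibitem[CJ82]{CJ82} A. Connes, V. F. R. Jones, {\it A ${\rm II_1}$ factor with two nonconjugate Cartan subalgebras.} Bull. Amer. Math. Soc. {\bf 6} (1982), 211--212.

\bibitem[CHH88]{CHH88} M. Cowling, U. Haagerup, R. Howe, {\it Almost $L^2$ matrix coefficients.} J. Reine Angew. Math. {\bf 387} (1988), 97--110.

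\bibitem[DKP23]{DKP23} C. Ding, S. Kunnawalkam Elayavalli, J. Peterson, {\it Properly proximal von Neumann algebras.} Duke Math. J. {\bf 172} (2023), 2821--2894.

\bibitem[FM77]{FM77} J. Feldman, C. C. Moore, {\it Ergodic equivalence relations, cohomology, and von Neumann algebras, I and II.} Trans. Amer. Math. Soc. {\bf 234} (1977), 289--359.

\bibitem[Fu99a]{Fu99a} A. Furman, {\it Gromov's measure equivalence and rigidity of higher rank lattices.} Ann. of Math. {\bf 150} (1999), 1059--1081.

\bibitem[Fu99b]{Fu99b} A. Furman, {\it Orbit equivalence rigidity.} Ann. of Math. {\bf 150} (1999), 1083--1108.

\bibitem[GG88]{GG88} S. L. Gefter, V. Ya. Golodets, {\it Fundamental groups for ergodic actions and actions with unit fundamental groups.} Publ. Res. Inst. Math. Sci. {\bf 24} (1988), 821--847.

\bibitem[Go22]{Go22} S. Gou\"ezel, {\it Exponential bounds for random walks on hyperbolic spaces without moment conditions.} Tunis. J. Math. {\bf 4} (2022), 635--671.

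\bibitem[GHW05]{GHW05} E. Guentner, N. Higson, S. Weinberger, {\it The Novikov conjecture for linear groups.} Publ. Math. IH\'ES {\bf 101} (2005), 243--268.

\bibitem[Ha79]{Ha79} U. Haagerup, {\it An example of a non nuclear ${\rm C}^*$-algebra, which has the metric approximation property.} Invent. Math. {\bf 50} (1979), 279--293.

\bibitem[Ha16]{Ha16} U. Haagerup, {\it Group ${\rm C}^*$-algebras without the completely bounded approximation property.} J. Lie Theory {\bf 26} (2016), 861--887.

\bibitem[HV13]{HV13} C. Houdayer, S. Vaes, {\it Type ${\rm III}$ factors with unique Cartan decomposition.} J. Math. Pures Appl. {\bf 100} (2013), 564--590.

\bibitem[Io15]{Io12} A. Ioana, {\it Cartan subalgebras of amalgamated free product ${\rm II_1}$ factors.} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 48} (2015), 71--130.

\bibitem[Io18]{Io18} A. Ioana, {\it Rigidity for von Neumann algebras.} Proceedings of the ICM (Rio de Janeiro, 2018), Vol. III, 1639--1672.

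\bibitem[La00]{La00} V. Lafforgue, {\it A proof of property (RD) for cocompact lattices of $\SL(3,\mathbf R)$ and $\SL(3,\C)$.} J. Lie Theory {\bf 10} (2000), 255--267.

\bibitem[LS11]{LS11} V. Lafforgue, M. de la Salle, {\it Noncommutative $L^p$-spaces without the completely bounded approximation property.} Duke Math. J. {\bf 160} (2011), 71--116.

\bibitem[OA26]{OA26} OpenAI, {\it Arithmeticity of twisted finite correspondences for lattices over local fields.} Preprint, September 2026, github.com/openai/math.

\bibitem[OP10a]{OP07} N. Ozawa, S. Popa, {\it On a class of ${\rm II_1}$ factors with at most one Cartan subalgebra.} Ann. of Math. {\bf 172} (2010), 713--749.

\bibitem[OP10b]{OP08} N. Ozawa, S. Popa, {\it On a class of ${\rm II_1}$ factors with at most one Cartan subalgebra, II.} Amer. J. Math. {\bf 132} (2010), 841--866.

\bibitem[Po06a]{Po01} S. Popa, {\it On a class of type ${\rm II_1}$ factors with Betti numbers invariants.} Ann. of Math. {\bf 163} (2006), 809--899.

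\bibitem[Po06b]{Po03} S. Popa, {\it Strong rigidity of ${\rm II_1}$ factors arising from malleable actions of w-rigid groups, I.} Invent. Math. {\bf 165} (2006), 369--408.

\bibitem[PV14a]{PV11} S. Popa, S. Vaes, {\it Unique Cartan decomposition for ${\rm II_1}$ factors arising from arbitrary actions of free groups.} Acta Math. {\bf 212} (2014), 141--198.

\bibitem[PV14b]{PV12} S. Popa, S. Vaes, {\it Unique Cartan decomposition for ${\rm II_1}$ factors arising from arbitrary actions of hyperbolic groups.} J. Reine Angew. Math. {\bf 694} (2014), 215--239.

\bibitem[PW75]{PW75} W. Pusz, S. L. Woronowicz, {\it Functional calculus for sesquilinear forms and the purification map.} Rep. Math. Phys. {\bf 8} (1975), 159--170.

\bibitem[Ta03]{Ta03} M. Takesaki, {\it Theory of operator algebras, II.} Encyclopaedia of Mathematical Sciences {\bf 125}, Springer, 2003.

\bibitem[Zi84]{Zi84} R. J. Zimmer, {\it Ergodic theory and semisimple groups.} Monographs in Mathematics {\bf 81}, Birkh\"auser, 1984.

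\end{thebibliography}

\end{document}
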